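\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,parskip,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Rd}{\mathbb{R}^4_\uparrow}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\la}{\lambda}
\newcommand{\sig}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\wick}[1]{{:}#1{:}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\title{The sharp rate of convergence to the directed landscape\\ in the RSK coupling}
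\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dauvergne and Vir\'ag used a limit of the RSK correspondence to couple the directed landscape $\cL$ with rescaled Brownian last passage models $\cL^a$. They proved that $\cL^a\to\cL$ in probability as $a\to-\infty$, and asked whether there is a polynomial rate and what the best exponent is. We show that the best exponent is $1/4$. At every point and in every $L^p$, the error has exact order $|a|^{-1/4}$. Up to a power of $\log|a|$, the upper bound also holds for the supremum over a compact set.

The proof compares two Brownian models inside a planar array of Pitman transforms. This comparison rests only on the Burke property and the RSK isometry. It therefore also constructs the directed landscape without determinantal formulas, which answers a second question of Dauvergne and Vir\'ag.
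\end{abstract}

\tableofcontents

\section{Introduction}

In 1999, Baik, Deift and Johansson \cite{BDJ} found the limit law of a single last passage value. Two decades later, Dauvergne, Ortmann and Vir\'ag \cite{DOV} found the joint limit of all last passage values in Brownian last passage percolation (LPP). This limit is the directed landscape $\cL$, a random continuous function on $\Rd=\{(x,s;y,t)\in\R^4:s<t\}$.

The directed landscape is expected to be for planar random metrics what Brownian motion is for random walks. For random walks the invariance principle has a quantitative form: the walk and its limit can be built on one probability space, with a known error. In this paper we prove such a statement for the directed landscape, and we find the exact order of the error in the natural coupling.

We state the main results here. The finer estimates behind them are given in Section \ref{S:results}. All Brownian motions are two-sided and have variance $2$.

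\subsection{The RSK coupling: existing results}

An \textbf{environment} is a sequence of continuous functions $f_\ell:\R\to\R$, called lines. We picture lines with larger index as lower. Last passage values are defined by
\begin{equation}\label{E:lpp}
f[(z,n)\to(z',m)]=\max_{z=t_n\le\dots\le t_{m-1}=z'}\ \sum_{\ell=m}^n \big(f_\ell(t_{\ell-1})-f_\ell(t_\ell)\big).
\end{equation}
The maximum of the empty set is $-\infty$. We allow $m=n+1$, in which case the value is $0$ if $z=z'$ and $-\infty$ otherwise.

For $a<0$, let $B^a=(B^a_k,k\in\Z)$ be independent Brownian motions of drift $a$, and set
\begin{equation}\label{E:La}
\cL^a(x,s;y,t)=B^a[(x,s)_a\to(y,t)_a]-\frac{a^2}{4}(t-s),\qquad (x,s)_a=(x-as/4,\ \fl{sa^3/8}+1).
\end{equation}
By \cite[Theorem 1.5]{DOV}, $\cL^a$ converges in law to $\cL$ as $a\to-\infty$.

Dauvergne and Vir\'ag \cite{DV} found all the environments $B^a$ inside a single directed landscape. Write $\cL(x^k,s;y^k,t)$ for the largest total length of $k$ disjoint paths from $(x,s)$ to $(y,t)$, see \cite{DZ21}, and put
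\begin{equation}\label{E:coupling}
\begin{split}
\sum_{i=1}^kB^a_i(x)&=\lim_{t\to-\infty}\cL((-at/2)^k,t;x^k,0)-\cL((-at/2)^k,t;0^k,0),\\
\sum_{i=1}^kB^a_{1-i}(x)&=\lim_{t\to\infty}\cL(0^k,0;(-at/2)^k,t)-\cL(x^k,0;(-at/2)^k,t).
\end{split}
\end{equation}
These formulas are a scaling limit of the Robinson--Schensted--Knuth correspondence. We call the resulting coupling the \textbf{RSK coupling}.

\begin{theorem}[Theorems 1.6 and 6.8, \cite{DV}]\label{T:DV}
For each $a$, the lines in \eqref{E:coupling} are independent Brownian motions of drift $a$. In this coupling $\cL^a\to\cL$ in probability as $a\to-\infty$, uniformly on compact subsets of $\Rd$.
\end{theorem}

On the half-plane $\{t\le0\}$ only the first line of \eqref{E:coupling} is needed, and Theorem \ref{T:DV} inverts RSK there. Its proof passes through Lusin's theorem and gives no rate. Problem 1.11 of \cite{DV} asks for a bound
\begin{equation}\label{E:problem}
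\E\sup_K|\cL^a-\cL|\le|a|^{-\alpha+o(1)}
\end{equation}
with some $\alpha>0$, for compact sets $K$ in the half-plane, and for the best value of $\alpha$.

\subsection{The main result: the exponent is \texorpdfstring{$1/4$}{1/4}}

We solve both parts of this problem, on the whole plane. Write $\|X\|_p=(\E|X|^p)^{1/p}$.

\begin{theorem}[Main]\label{T:main}
Let $p\in[1,\infty)$, let $u\in\Rd$, and let $K\subset\Rd$ be compact. There are constants $c,C>0$ such that the following hold in the RSK coupling.
\begin{enumerate}
\item (Pointwise rate) For all sufficiently negative $a$,
$$
c|a|^{-1/4}\le\|\cL^a(u)-\cL(u)\|_p\le C|a|^{-1/4}.
$$
The lower bound also holds for the standard deviation of $\cL^a(u)-\cL(u)$.
\item (Uniform rate) For all sufficiently negative $a$,
$$
\Big\|\sup_K|\cL^a-\cL|\Big\|_p\le C|a|^{-1/4}\log^9|a|.
$$
\item (Almost sure convergence) If $a_n\le-n^\epsilon$ for some $\epsilon>0$, then almost surely $\sup_K|\cL^{a_n}-\cL|\le|a_n|^{-1/4+o(1)}$.
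\end{enumerate}
\end{theorem}

Thus, for every nonempty compact $K$, \eqref{E:problem} holds with $\alpha=1/4$ and fails for all larger $\alpha$. No change of the deterministic centering in \eqref{E:La} can improve the rate. In unscaled terms, last passage values across $n$ lines in a box of width $n$ fluctuate on the scale $n^{1/3}$, and the directed landscape reproduces them with an error of order $n^{1/4}$.

\subsection{A direct construction of the directed landscape}

We prove the upper bounds by showing that $\cL^a$ is Cauchy. This argument does not assume that a limit exists, so it gives a new proof of existence.

\begin{theorem}\label{T:construction}
There is a random continuous function $\cL:\Rd\to\R$ with the following property. Each $\cL^a$ can be coupled with $\cL$ so that, for every compact $K$ and all sufficiently negative $a$,
$$
\E\sup_K|\cL^a-\cL|\le C_K|a|^{-1/4}\log^9|a|.
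$$
\end{theorem}

Apart from standard facts about Brownian motion, the proof of Theorem \ref{T:construction} uses only the three properties of the two-line Pitman transform listed in Proposition \ref{P:pitman}. It makes no use of random matrices or the Airy line ensemble. This answers \cite[Problem 1.10]{DV}, which asks for a construction from Brownian LPP that avoids determinantal formulas. The argument does not identify the one-point law of the limit as Tracy--Widom.

\subsection{Proof strategy}

The proof has four steps.

First, we place two environments $B^a$ and $B^b$ on the axes of a planar array of lines related by Pitman transforms. Every point of the array has a macroscopic position and time, and many points share the same ones. We call such points matched. The task is to show that last passage values barely distinguish matched points.

The second step is deterministic. Given an initial condition, let $U$ be the difference between the heights at two matched points. The height at the first point can be expressed through a large family of disjoint paths, the truss of \cite{DV}. We never estimate the shape of the truss. Instead we show that if $U$ decreases as the slope of the initial condition increases, then the truss misses the geodesic to the second point. In that case $U$ is determined by data to the left of this point.

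The third step is the core of the paper. For Brownian initial data, the second step makes $U$ nearly independent of a variable $Z$ for which both $Z$ and $Z+U$ have explicit laws. So the cumulants of $U$ are nearly explicit. This gives concentration of $U$, and concentration in turn gives the monotonicity needed in the second step. The loop closes. At matched points the explicit second and third cumulants vanish, while the fourth has order $1/|a|$. This is the source of the exponent $1/4$, in both the upper and the lower bound.

Finally, we squeeze point-to-point values between stationary ones, and move the two endpoints from one axis of the array to the other in a bounded number of steps.

\subsection{Future research directions}

We have not tried to optimize the logarithm in Theorem \ref{T:main}, and our lower bound is specific to the RSK coupling. This leaves the following questions.

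\begin{problem}
Show that $|a|^{1/4}(\cL^a(u)-\cL(u))$ converges in law. Use the tails of the limit to find the correct power of $\log|a|$ in the uniform rate.
\end{problem}

\begin{problem}
Is there any coupling in which \eqref{E:problem} holds for all compact $K$ with some $\alpha>1/4$?
\end{problem}

\subsection{Background and related work}

Convergence to the directed landscape was first proved in \cite{DOV}, and was extended to other solvable last passage models in \cite{DV21}. Dauvergne and Syed \cite{DS} recently gave a shorter construction. These proofs start from convergence to the Airy line ensemble. A different route starts from convergence to the KPZ fixed point \cite{DZ24}. Rahman \cite{Rah} showed that the landscape is a measurable function of its narrow wedge profile. All of these results are qualitative, and we know of no earlier polynomial rate for the convergence of an LPP model to the full landscape. The closest work is \cite{DV}, from which we take the coupling, its description by sorting, and the idea of the truss.

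The Brownian Burke property is due to Harrison and Williams \cite{HW} and O'Connell and Yor \cite{OY}. For Pitman transforms and the RSK isometry see \cite{NY,BBO,DOV}. The interlacing argument in Lemma \ref{L:exchange} is of the type used in \cite{BGHH,DZ21}.

Our probabilistic estimates belong to the coupling approach to KPZ exponents. Bounding fluctuations and exit points in terms of each other goes back to Cator and Groeneboom \cite{CG} and Bal\'azs, Cator and Sepp\"al\"ainen \cite{BCS}. The identities \eqref{E:mgf} and \eqref{E:EJS} are forms of the identity of Rains \cite{Rains} and Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}. Expansions of a similar kind were used to bound central moments by Noack and Sosoe \cite{NS} and by Emrah, Georgiou and Ortmann \cite{EGO}. Lemma \ref{L:exit} follows the exit point argument of \cite{EJS}, which Sorensen adapted to Brownian LPP \cite[Section 3.4]{Sor}. Squeezing point-to-point increments between stationary ones is due to Cator and Pimentel \cite{CP}. What is new here is the use of these ideas at two points that lie in different environments, where the usual $1/3$ fluctuations cancel.

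\section{Main results in detail: three comparisons in the Pitman array}\label{S:results}

A line $f$ has \textbf{slope} $c$ if $f(z)/z\to c$ as $|z|\to\infty$. If $f_1$ has smaller slope than $f_2$, their \textbf{Pitman transform} is
$$
\cP(f_1,f_2)=(f_1+S,\ f_2-S),\qquad S(y)=\max_{z\le y}\big(f_2(z)-f_1(z)\big).
$$
It exchanges the two slopes, and we say that it moves $f_2$ above $f_1$. Adding constants to the inputs only adds constants to the outputs. Accordingly, \emph{all statements about the law or the independence of lines refer to their increments.}

Let $b<a<0$. A \textbf{level} is a vertex $(k,m)$ of a lattice rectangle $[-I,I]\times[-J,J]$. We attach a line $\alpha_{k,m}$ to the edge from $(k-1,m)$ to $(k,m)$, and a line $\beta_{k,m}$ to the edge from $(k,m-1)$ to $(k,m)$. The lines $\alpha_{k,J}$ and $\beta_{-I,m}$ are independent Brownian motions of drifts $a$ and $b$ respectively. The other lines are defined by
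\begin{equation}\label{E:array}
(\alpha_{k,m-1},\beta_{k,m})=\cP(\beta_{k-1,m},\alpha_{k,m}).
\end{equation}
We call this the \textbf{Pitman array}. Lemma \ref{L:identify} shows that its axes
\begin{equation}\label{E:axes}
B^a_k=\alpha_{k,0},\qquad B^b_m=\beta_{0,m}
\end{equation}
have the same joint law as in the RSK coupling.

A \textbf{staircase} is a lattice path with steps $(1,0)$ and $(0,1)$. Its lines, read in order, form an environment. A \textbf{point} is a triple $P=(k,m,z)$ with $z\in\R$, and $P+v$ denotes $(k,m,z+v)$. We say that $P$ is \textbf{below} $Q=(k',m',z')$ if $k\ge k'$ and $m\ge m'$. In that case set
$$
L(P,Q)=f[(z,n)\to(z',1)],
$$
where $f_1,\dots,f_n$ are the lines on a staircase from $(k',m')$ to $(k,m)$. By Lemma \ref{L:array}, the choice of staircase does not matter. Using one further independent Brownian motion $B_*$ without drift, define the \textbf{stationary profiles}
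$$
G^\la(P)=\max_{z\in\R}\ B_*(z)+\la z+L((I,J,z),P),\qquad\la>a.
$$

For all estimates we fix $R\ge1$ and use the following conventions:
\begin{equation}\label{E:standing}
N=|a|,\quad M=|b|,\quad N<M\le N^2,\quad \sig=N^{-1/4},\quad I=\lceil RN^3\rceil,\quad J=\lceil RM^3\rceil.
\end{equation}
Constants $c,C>0$ depend only on $R$ and may change from line to line. We always take $N$ large in terms of $R$. The macroscopic position and time of $P=(k,m,z)$ are
$$
\sx(P)=z+\frac{2k}{N^2}+\frac{2m}{M^2},\qquad \st(P)=-\frac{8k}{N^3}-\frac{8m}{M^3}.
$$
A \textbf{matched pair} consists of points
\begin{equation}\label{E:matched}
P=(k+i,m,x),\qquad P'=(k,m+j,x'),\qquad i,j\ge0,
\end{equation}
with $|\sx(P)-\sx(P')|\le1/N$ and $|\st(P)-\st(P')|\le1/N$. Our first comparison gives the size of the height difference across a matched pair.

\begin{theorem}[Stationary profiles]\label{T:stationary}
Let $(P,P')$ be a matched pair, and let $\phi(z)$ be $G^0(P+z)-G^0(P'+z)$ minus its mean.
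\begin{enumerate}
\item (Upper bound) $\|\phi(0)\|_p\le Cp^8\sig$ for all $p\ge1$.
\item (Lower bound) If $M=N^2$ and $i\ge N^3/R$, then $\|\phi(0)-\phi(-1)\|_2\ge c\sig$.
\end{enumerate}
\end{theorem}

Call a random variable $\cE$ \textbf{negligible} if
$$
\|\cE\|_1\le C\sig^2\log^{20}N\qquad\text{and}\qquad\|\cE\|_{\log N}\le C\sig\log^9N.
$$
Interpolation between $L^1$ and $L^{2p}$ then gives $\|\cE\|_p=o(\sig)$ for each fixed $p$. The second comparison says that point-to-point values see the same height difference as $G^0$.

\begin{theorem}[Moving one endpoint]\label{T:move}
Let $(P,P')$ be a matched pair. Let $O$ be below both points, with $\st(P)-\st(O)\ge1/R$ and $|\sx(P)-\sx(O)|\le R$. Then
$$
L(O,P)-L(O,P')=G^0(P)-G^0(P')+\cE,
$$
where $\cE$ is negligible.
\end{theorem}

The third comparison concerns $\cL^a$ and $\cL^b$, built from the axes \eqref{E:axes}. To leading order, their difference is a sum of one term for each endpoint.

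\begin{theorem}[Moving both endpoints]\label{T:expansion}
Let $K\subset\Rd$ be compact, and let $R$ be large in terms of $K$. There are centered random fields $\Phi,\Phi^*$ such that for every $u=(x,s;y,t)\in K$,
\begin{equation}\label{E:expansion}
\cL^a(u)-\cL^b(u)=\Phi^*(x,s)+\Phi(y,t)+\cE(u),
\end{equation}
where $\cE(u)$ is negligible. Moreover, for fixed $p$ and large $N$,
\begin{equation}\label{E:cauchy}
\|\cL^a(u)-\cL^b(u)\|_p\le Cp^8\sig,\qquad\Big\|\sup_K|\cL^a-\cL^b|\Big\|_{\log N}\le C\sig\log^9N.
\end{equation}
\end{theorem}

Section \ref{S:paths} contains the deterministic part of the argument. Theorem \ref{T:stationary} is proved in Section \ref{S:stationary}, and the remaining theorems in Section \ref{S:landscape}.

\section{Preliminaries}

\subsection{Last passage percolation and Pitman transforms}

For nondecreasing vectors $\mathbf z,\mathbf z'\in\R^q$, the multi-path value $f[(\mathbf z,n)\to(\mathbf z',1)]$ is the largest total length of $q$ disjoint paths. Here path $r$ has jump times $z_r=t_{r,n}\le\dots\le t_{r,0}=z'_r$, its length is the sum in \eqref{E:lpp}, and disjointness means that $t_{r,\ell}\le t_{r+1,\ell+1}$. We write $z^q=(z,\dots,z)\in\R^q$.

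\begin{proposition}\label{P:pitman}
The Pitman transform has the following properties.
\begin{enumerate}
\item (Isometry; \cite[Lemma 4.3]{DV}) Applying $\cP$ to two adjacent lines of $(f_1,\dots,f_n)$ preserves the sum of the lines and all values $f[(\mathbf z,n)\to(\mathbf z',1)]$.
\item (Rotation; \cite[Section 4.2]{DV}) Let $(f_1,f_2)^*(z)=(-f_2(-z),-f_1(-z))$. If $g=\cP f$, then $f^*=\cP g^*$.
\item (Burke property; \cite[Theorem 4]{OY}) Let $f_1,f_2$ be independent Brownian motions of drifts $c<\la$, and let $g=\cP f$. Then $g_1,g_2$ are independent Brownian motions of drifts $\la,c$. For each $y$, the variable $g_1(y)-f_2(y)$ is exponential with mean $2/(\la-c)$, and is independent of the increments of $g$ on $(-\infty,y]$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{L:burke}
Let $f_1,\dots,f_n,W$ be independent Brownian motions of drifts $c_1,\dots,c_n,\la$, with all $c_\ell<\la$. Move $W$ to the top by $n$ Pitman transforms, and call the result $\hat e=(h,\hat f_1,\dots,\hat f_n)$. Then
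$$
h(y)=\max_z\ W(z)+f[(z,n)\to(y,1)],
$$
and $\hat e$ consists of independent Brownian motions of drifts $\la,c_1,\dots,c_n$. The variable $h(y)-W(y)$ is a sum of independent exponentials with means $2/(\la-c_\ell)$. This variable, the increments of $\hat e$ on $(-\infty,y]$, and the increments of $W$ on $[y,\infty)$ are independent.
\end{lemma}

\begin{proof}
The formula for $h$ follows from the definition of $\cP$. Now apply the Burke property $n$ times. At each step, the new exponential and the increments of the outputs before time $y$ are functions of the increments of the inputs before time $y$. Hence each exponential is independent of everything produced after it up to time $y$. All these objects are independent of the increments of $W$ after time $y$.
\end{proof}

For $V,W:\R\to[-\infty,\infty)$, write $V\preceq W$ if
$$
V(z)+W(z')\le V(z\wedge z')+W(z\vee z')\qquad\text{for all }z,z'.
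$$
For finite functions this says that $W-V$ is nondecreasing. The relation is preserved by evolution across a line $f$, that is, by the map sending $W$ to $y\mapsto\sup_{z\le y}W(z)+f(y)-f(z)$. Indeed, if $z\le y$ and $z'\le y'$, then $z\wedge z'\le y\wedge y'$ and $z\vee z'\le y\vee y'$.

\subsection{Basic properties of the array}

\begin{lemma}\label{L:array}
The Pitman array has the following properties.
\begin{enumerate}
\item (Measure preservation) The lines on any staircase are independent Brownian motions. The $\alpha$-lines have drift $a$ and the $\beta$-lines have drift $b$. In particular, the restriction to a smaller rectangle is a Pitman array.
\item (Isometry) $L(P,Q)$ does not depend on the choice of staircase.
\item (Rotation) The lines $\alpha^*_{k,m}(z)=-\alpha_{1-k,-m}(-z)$ and $\beta^*_{k,m}(z)=-\beta_{-k,1-m}(-z)$ form a Pitman array. Its last passage values satisfy $L^*(-Q,-P)=L(P,Q)$.
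\item (Stationarity) $G^\la(k,m,\cdot)$ is a Brownian motion of drift $\la$, independent of the lines in $[-I,k]\times[-J,m]$. At every level of that rectangle, $G^\la$ is obtained by evolving $G^\la(k,m,\cdot)$. If $\la\le\la'$, then $G^\la\preceq G^{\la'}$ at every level.
\end{enumerate}
\end{lemma}

\begin{proof}
Every staircase extends to one from $(-I,-J)$ to $(I,J)$. Each of these is reached from the staircase through $(-I,J)$ by flipping corners. By \eqref{E:array}, a flip applies $\cP$ to two adjacent lines. So part 1 follows from the Burke property. Part 2 follows in the same way from the isometry, applied in the rectangle spanned by the two levels.

The rotated lines satisfy \eqref{E:array} by Proposition \ref{P:pitman}.2. Their inputs come from the staircase through $(I,-J)$, so they have the correct law by part 1. Reversing paths gives the formula for $L^*$.

For part 4, take a staircase through $(-I,m)$ and $(k,m)$. Its portion before $(k,m)$ generates the lines in the rectangle. Its portion after $(k,m)$, together with $B_*$, determines $G^\la(k,m,\cdot)$. Now use Lemma \ref{L:burke}, part 2, and the preservation of $\preceq$.
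\end{proof}

\subsection{The directed landscape}

The facts in this subsection are used only in Section \ref{SS:main-proof}. In particular, they play no role in Theorem \ref{T:construction}.

\begin{proposition}[Definition 10.1, Lemma 10.2 and Proposition 1.6, \cite{DOV}]\label{P:landscape}
The directed landscape has independent increments on disjoint time intervals, and has the same law as $\cL(-y,-t;-x,-s)$. In addition:
\begin{enumerate}
\item (Scaling and shear) Let $\Theta(x,s)=(\rho^2x+\varkappa s,\rho^3s)$ with $\rho>0$, $\varkappa\in\R$. There is a linear function $\omega:\R^2\to\R$ such that $\rho^{-1}\cL(\Theta q;\Theta q')+\omega(q')-\omega(q)$ is a directed landscape.
\item (Continuity) For $u,u'$ in a compact set $K\subset\Rd$ we have $\|\cL(u)-\cL(u')\|_2\le C_K|u-u'|^{3/10}$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{L:identify}
For any $b<a<0$, the lines $(B^a_k)_{-I<k\le I}$ and $(B^b_m)_{-J<m\le J}$ in the RSK coupling have the same joint law as the axes \eqref{E:axes}.
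\end{lemma}

\begin{proof}
We first treat positive indices. By \cite[Theorem 2.5]{DV}, $B^a$ is the Busemann shear of $B^b$ with parameter $a-b$. Apply \cite[Theorem 2.4]{DV} to $B^b$ with its drift removed, with $J$ slopes equal to $0$ and $I$ slopes equal to $a-b$. This gives independent Brownian motions $f_1,\dots,f_{J+I}$, the first $J$ of drift $b$ and the rest of drift $a$, such that
$$
f_m=B^b_m\quad(m\le J),\qquad\sum_{r=1}^kB^a_r(x)=f[(-\infty,(J+1,\dots,J+k))\to(x^k,1)]\quad(k\le I).
$$
The last expression is the $k$-path value for paths that start at time $-\infty$ on the lines $J+1,\dots,J+k$. By \cite[Theorem 2.2]{DV}, it equals the sum of the top $k$ lines after the last $I$ lines of $f$ have been moved above the first $J$. This is exactly the relation between the two axes in the quadrant $[0,I]\times[0,J]$ of the array.

In the RSK coupling, the lines with nonpositive index form an independent rotated copy of those with positive index, by \eqref{E:coupling} and Proposition \ref{P:landscape}. The same holds in the array. Indeed, the quadrants $[-I,0]\times[-J,0]$ and $[0,I]\times[0,J]$ are generated by disjoint portions of one staircase, and the rotation in Lemma \ref{L:array}.3 exchanges them.
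\end{proof}

\section{Sorting and disjoint paths}\label{S:paths}

This section is deterministic. Fix $i,j\ge0$ and $x,x'\in\R$, and put $n=i+j$. Let $f_1,\dots,f_j$ have slope $b$, and let $f_{j+1},\dots,f_n$ have slope $a>b$. Let $g$ be obtained from $f$ by moving the last $i$ lines above the first $j$, as in \eqref{E:array}. For $W:\R\to[-\infty,\infty)$, define
$$
\Ga[W]=\sup_zW(z)+g[(z,n)\to(x,i+1)],\qquad\Ga'[W]=\sup_zW(z)+f[(z,n)\to(x',j+1)].
$$
We call $W$ an \textbf{initial condition} if it is upper semicontinuous, these two values are finite, and for some $\la>a$ we have $W(z)\le\la z$ for all sufficiently negative $z$. We then set
$$
U[W]=\Ga[W]-\Ga'[W].
$$
Our goal is the following proposition.

\begin{proposition}\label{P:deterministic}
Let $W_0\preceq W_1\preceq W\preceq W_2\preceq W_3$ be initial conditions with $U[W_0]>U[W_1]$ and $U[W_2]>U[W_3]$. Then:
\begin{enumerate}
\item (Monotonicity) $U[W_2]\le U[W]\le U[W_1]$.
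\item (Locality) Suppose that $W$ is a line of slope greater than $a$. Let $\hat e$ be obtained from $e=(f_{j+1},\dots,f_n,W)$ by moving $W$ to the top. Then $U[W]$ equals a measurable function of the increments of $f_1,\dots,f_j$ and the increments of $\hat e$ on $(-\infty,x']$. This function depends only on $i,j,x,x'$.
\end{enumerate}
\end{proposition}

To prove it, we express both heights through paths in $f$. Put $f_0=0$ and $f_{n+1}=W$. For $q\in\{i,i+1\}$, a \textbf{$q$-pattern} is an array $t=(t_{r,\ell}:1\le r\le q,\ 0\le\ell<j+r)$ such that
$$
t_{r,0}=x,\qquad t_{r,\ell+1}\le t_{r,\ell},\qquad t_{r,\ell}\le t_{r+1,\ell+1}
$$
whenever these entries are defined. Its weight is $\sum_{r,\ell}(f_{\ell+1}-f_\ell)(t_{r,\ell})$. A pattern lists the jump times of $q$ disjoint paths to $(x,1)$, where path $r$ starts at time $-\infty$ on line $j+r$.

A \textbf{free path} is a sequence $x'=\ga_j\ge\dots\ge\ga_n$. Its weight is $f_{j+1}(x')+\sum_{\ell>j}(f_{\ell+1}-f_\ell)(\ga_\ell)$, so the largest weight of a free path is $\Ga'[W]$. A free path \textbf{avoids} an $i$-pattern $\pi$ if $\pi_{i,\ell}\le\ga_{\ell+1}$ for $j\le\ell<n$. Define:
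\begin{itemize}
\item $F$, the largest weight of an $i$-pattern (this does not involve $W$);
\item $A[W]$, the largest weight of an $(i+1)$-pattern;
\item $A^\circ[W]$, the largest weight of an $(i+1)$-pattern with $t_{i+1,j}\le x'$;
\item $H[W]$, the largest total weight of an $i$-pattern and a free path avoiding it.
\end{itemize}
By the assumptions on slopes, each weight tends to $-\infty$ as the smallest entry, $t_{1,j}$ or $\ga_n$, tends to $-\infty$. So every one of these maxima is attained, unless it is $-\infty$. Clearly
\begin{equation}\label{E:trivial}
A^\circ[W]\le A[W],\qquad H[W]\le F+\Ga'[W].
\end{equation}
We need two lemmas.

\begin{lemma}\label{L:truss}
$\Ga[W]=A[W]-F$.
\end{lemma}

\begin{proof}
If $i=0$ this is the definition. If $j=0$, all entries of a pattern equal $x$, and both sides equal $W(x)$. So let $i,j\ge1$. For $z\le x$, let $A_z$ be the largest weight of an $(i+1)$-pattern with $t_{i+1,n}=z$, with the term $W(z)$ omitted. It is enough to show that $A_z-F=g[(z,n)\to(x,i+1)]$.

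If $i$ disjoint paths start at $(T,n)$, then disjointness forces $t_{r,\ell}=T$ for $r\le i$ and $\ell\ge j+r$. The remaining jump times form a pattern, and the total length is its weight minus $\sum_{r\le i}f_{j+r}(T)$. Hence, for all sufficiently negative $T$,
$$
A_z-F=f[((T^i,z),n)\to(x^{i+1},1)]-f[(T^i,n)\to(x^i,1)].
$$
By the isometry we may replace $f$ with $g$ on the right. The last of $i+1$ disjoint paths ending at $(x,1)$ stays on lines $i+1,\dots,n$ until time $x$. So the right side is at most $g[(z,n)\to(x,i+1)]$. Equality holds if an optimal $i$-tuple in $g$ from $(T^i,n)$ to $(x^i,1)$ has left the lines $i+1,\dots,n$ by time $z$.

An $i$-tuple that has not done so spends time at least $z-T$ on lines of slope $b$. Its length is at most $ia(x-T)-(a-b)(z-T)+o(|T|)$. The $i$-tuple that jumps at once to the top $i$ lines has length $ia(x-T)+o(|T|)$. So equality holds when $T$ is sufficiently negative.
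\end{proof}

\begin{lemma}\label{L:exchange}
Let $V\preceq W$ be initial conditions. Then:
\begin{enumerate}
\item $A[V]+A^\circ[W]\le A^\circ[V]+A[W]$.
\item $H[V]+\Ga'[W]\le\Ga'[V]+H[W]$.
\item $H[V]+A^\circ[W]\le A^\circ[V]+H[W]$.
\item If $U[V]>U[W]$, then $A^\circ[V]=A[V]$ and $H[W]=F+\Ga'[W]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We will repeatedly replace two entries having the same index $\ell$ by their minimum and maximum. The entry $\ga_j=x'$ will never change. Such exchanges preserve the sum of all terms involving $f_1,\dots,f_n$. The initial conditions enter only through the two entries of index $n$. If afterwards the smaller of these is weighted with $V$ and the larger with $W$, then the total weight does not decrease, because $V\preceq W$. In parts 1--3 we may assume that the left side is finite.

\textbf{Part 1.} Let $t,t'$ attain $A[V]$ and $A^\circ[W]$. Then $t\wedge t'$ is a candidate for $A^\circ[V]$, and $t\vee t'$ is a candidate for $A[W]$.

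\textbf{Part 2.} Let $(\pi,\ga)$ attain $H[V]$, and let $\ga'$ attain $\Ga'[W]$. Use $\ga\wedge\ga'$ for $\Ga'[V]$ and $(\pi,\ga\vee\ga')$ for $H[W]$.

\textbf{Part 3.} Let $(\pi,\ga)$ attain $H[V]$, and let $t$ attain $A^\circ[W]$. Regard $\ga$ as row $i+1$ of $\pi$, defined only for $\ell\ge j$. On all common entries, give the minimum to $t$ and the maximum to $(\pi,\ga)$. Since $t_{i+1,j}\le x'=\ga_j$, these two entries do not change. Hence all constraints are preserved, and we obtain candidates for $A^\circ[V]$ and $H[W]$.

\textbf{Part 4.} Let $t$ attain $A[V]$, and write $\tau_\ell=t_{i+1,\ell}$ for its last row. Let $\ga$ attain $\Ga'[W]$. We claim that
\begin{equation}\label{E:apart}
\tau_j<x'\qquad\text{and}\qquad\tau_\ell<\ga_{\ell+1}\quad(j\le\ell<n).
\end{equation}
If the first inequality fails, set $\ell_0=j$. Otherwise, if the second fails at $\ell$, set $\ell_0=\ell+1$. At all indices from $\ell_0$ to $n$, replace $\tau$ by $\tau\vee\ga$ and $\ga$ by $\tau\wedge\ga$. By the choice of $\ell_0$, both sequences remain monotone and keep their entries of index $j$. The last row of $t$ has only increased, so $t$ is still a pattern. Weight the new pattern with $W$ and the new free path with $V$. This gives $A[V]+\Ga'[W]\le A[W]+\Ga'[V]$. By Lemma \ref{L:truss} we get $U[V]\le U[W]$, a contradiction. So \eqref{E:apart} holds, and in particular $A^\circ[V]=A[V]$.

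Next let $\pi$ attain $F$. For $r\le i$ and $\ell<j+r$, replace $\pi_{r,\ell}$ by $\pi_{r,\ell}\wedge t_{r+1,\ell}$ and $t_{r+1,\ell}$ by $\pi_{r,\ell}\vee t_{r+1,\ell}$. Constraints between two modified entries are preserved. The unmodified entries of $t$ are its first row and the entries $t_{r,j+r-1}$. In every constraint between such an entry and a modified one, the unmodified entry is the smaller. So both arrays are still patterns. Their total weight is unchanged, so the new $\pi$ attains $F$. It satisfies $\pi_{i,\ell}\le\tau_\ell<\ga_{\ell+1}$ for $j\le\ell<n$, where $\tau$ is the original last row. Thus $\ga$ avoids $\pi$, and $H[W]=F+\Ga'[W]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:deterministic}]
By Lemma \ref{L:exchange}.4, we have $A^\circ=A$ at $W_2$ and $H=F+\Ga'$ at $W_1$. By \eqref{E:trivial} and Lemma \ref{L:exchange}.1, the first identity passes to $W$ and then to $W_1$. By Lemma \ref{L:exchange}.2, the second passes to $W$ and then to $W_2$. So by Lemma \ref{L:truss},
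$$
U=A^\circ-H\qquad\text{at each of }W_1,W,W_2.
$$
Monotonicity now follows from Lemma \ref{L:exchange}.3.

For locality, fix the vector $\mathbf z\in\R^{i+1}$ of entries with index $j$. This is $(t_{1,j},\dots,t_{i+1,j})$ for $A^\circ$, and $(\pi_{1,j},\dots,\pi_{i,j},x')$ for $H$. In both cases $z_{i+1}\le x'$. Given $\mathbf z$, the entries with $\ell<j$ and those with $\ell>j$ can be optimized separately. The terms involving $f_1,\dots,f_j$ are increments of these lines. The maximum of the remaining terms is
$$
e[(z_1^{i+1},i+1)\to(\mathbf z,1)]+\sum_{r=1}^{i+1}e_r(z_1).
$$
By the isometry we may replace $e$ with $\hat e$. After subtracting $\sum_r\hat e_r(x')$, this expression depends only on the increments of $\hat e$ on $(-\infty,x']$. The subtracted term cancels in $A^\circ-H$.
\end{proof}

\section{Stationary profiles at matched points}\label{S:stationary}

In this section we prove Theorem \ref{T:stationary}. Fix a matched pair as in \eqref{E:matched}. It helps to shift the second point to the right, so for $v\ge0$ we set
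$$
U^\la_v=G^\la(P)-G^\la(P'+v),\qquad X^\la_v=U^\la_v-\E U^\la_v,
$$
$$
\delta^\la(v)=1-\P\big(U_v^{\la-1/\sig}>U_v^\la>U_v^{\la+1/\sig}\big),\qquad w(\la)=1+\sig^2\la^2.
$$
We will bound $X$ and $\delta$ in terms of each other. The outcome is the following proposition, which contains Theorem \ref{T:stationary}.1.

\begin{proposition}\label{P:moments}
For $|\la|\le N/2$ and $p\ge1$ we have $\|X^\la_0\|_p\le Cp^8w(\la)\sig$. For $|\la|\le1/\sig$ and $\kappa\ge1$ we have $\delta^\la(\kappa\sig^2)\le C\exp(-c\kappa^{1/8})$.
\end{proposition}

\subsection{An approximate formula for moments}

Let $f$ be the lines on the staircase $(k,m)\to(k,m+j)\to(k+i,m+j)$. Then the environment $g$ of Section \ref{S:paths} consists of the lines on $(k,m)\to(k+i,m)\to(k+i,m+j)$. Fix $\la$ and put
$$
W=G^\la(k+i,m+j,\cdot),\qquad h=G^\la(k,m+j,\cdot).
$$
Then $U^\la_v=U[W]$, with $x'+v$ in place of $x'$, and $h$ is the top line of $\hat e$. Let $\cF_v$ be generated by the increments of $f_1,\dots,f_j$ and the increments of $\hat e$ on $(-\infty,x'+v]$. Apply Proposition \ref{P:deterministic}.2 with $W_1=W_2=W$, and with $W_0,W_3$ the profiles of drifts $\la\mp1/\sig$. This gives:
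\begin{equation}\label{E:local}
U^\la_v\text{ agrees with an $\cF_v$-measurable variable off an event of probability }\delta^\la(v).
\end{equation}

Let $x_*\ge x\vee(x'+v)$, and define
$$
Z=h(x'+v)-W(x_*),\qquad\text{so that}\qquad Z+U_v^\la=G^\la(P)-W(x_*).
$$
Lemma \ref{L:burke} gives the laws of both variables. The first is the independent sum of $W(x'+v)-W(x_*)$ and $i$ exponentials of mean $2/(\la-a)$. The second is the independent sum of $W(x)-W(x_*)$ and $j$ exponentials of mean $2/(\la-b)$. In particular,
\begin{equation}\label{E:mean}
\E U^\la_v=\mu(\la)-\la v,\qquad\text{where}\qquad\mu(\la)=\la(x-x')+\frac{2j}{\la-b}-\frac{2i}{\la-a}.
\end{equation}
Dividing the two moment generating functions, we find that for small $\zeta$,
\begin{equation}\label{E:mgf}
\E\Big[e^{\zeta X_v^\la}\frac{e^{\zeta Z}}{\E e^{\zeta Z}}\Big]=e^{\psi(\zeta)},\qquad\psi(\zeta)=v\zeta^2+\frac12\int_{\la-2\zeta}^\la\big(\mu(\la')-\mu(\la)\big)\,d\la'.
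\end{equation}
Since $i\le CN^3$, $j\le CM^3$ and $|x-x'|\le CM$, the same two laws give the crude bound
\begin{equation}\label{E:crude}
\|X^\la_0\|_p\le CpM^{1/2}\le CpN,\qquad|\la|\le N/2.
\end{equation}

The matching condition enters through the identities
$$
\mu'(0)=\sx(P)-\sx(P'),\qquad\mu''(0)=\tfrac12(\st(P)-\st(P')).
$$
For complex $|\la|\le N/2$ we have $|\mu'''(\la)|\le C/N$, and therefore $|\mu'(\la)|\le C(1+|\la|^2)/N$. So we can fix $C_0\ge1$ such that, for real $|\la|\le N/4$ and complex $\la'$,
\begin{equation}\label{E:v0}
|\mu'(\la')|\le\tfrac12v_0(\la)\quad\text{whenever }|\la'-\la|\le2/\sig,\qquad\text{where }v_0(\la)=C_0w(\la)\sig^2.
\end{equation}

If $X^\la_v$ were independent of $Z$, then by \eqref{E:mgf} its $p$th moment would be $\mathfrak m_p=\partial_\zeta^pe^{\psi(\zeta)}|_{\zeta=0}$. The next lemma bounds the error in this approximation.

\begin{lemma}\label{L:moment}
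Let $|\la|\le N/4$ and $v\ge v_0(\la)$, let $p\ge2$ be even, and write $X=X^\la_v$. Then
\begin{equation}\label{E:moment}
|\E X^p-\mathfrak m_p|\le\sum_{d=1}^p\|X\|_p^{p-d}\Delta^d,\qquad\text{where}\quad\Delta=Cp^2\sum_{\nu\ge0}(2^\nu v)^{1/2}\,\delta^\la(2^\nu v)^{3/(4p)}.
\end{equation}
Consequently $\|X\|_p\le3\Delta+Cpv^{1/2}$.
\end{lemma}

\begin{proof}
Define the Wick powers of a variable $Y$ by $e^{\zeta Y}/\E e^{\zeta Y}=\sum_d\wick{Y^d}\,\zeta^d/d!$. Differentiating \eqref{E:mgf} $p$ times at $0$ gives
\begin{equation}\label{E:wick}
\mathfrak m_p-\E X^p=\sum_{d=1}^p\binom pd\E\big[X^{p-d}\,\wick{Z^d}\big].
\end{equation}

We split $Z$ into dyadic scales. Let $\nu_*\ge0$ be minimal with $2^{\nu_*}v\ge M$, and take $x_*=x\vee(x'+2^{\nu_*}v)$. Put
$$
Z_\nu=h(x'+v)-h(x'+2^\nu v)\quad(0\le\nu\le\nu_*),\qquad Z_{\nu_*+1}=Z.
$$
Since $Z_0=0$, for $d\ge1$ we have $\wick{Z^d}=\sum_{\nu\le\nu_*}D_\nu$, where $D_\nu=\wick{Z_{\nu+1}^d}-\wick{Z_\nu^d}$. Fix $\nu$ and write $V=2^\nu v$. The variable $Z_\nu$ is $\cF_V$-measurable. By Lemma \ref{L:burke}, $Z_{\nu+1}-Z_\nu$ is independent of $\cF_V$, also when $\nu=\nu_*$. Hence $\E[D_\nu\mid\cF_V]=0$.

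We next bound $D_\nu$. Let $Y$ be $Z_\nu$ or $Z_{\nu+1}$. Its explicit law shows that $|\log\E e^{\zeta(Y-\E Y)}|\le C$ for complex $|\zeta|\le V^{-1/2}$. For $Y=Z$ this uses $V\ge M$. For $q\ge1$, Cauchy's formula on the circle of radius $V^{-1/2}/q$ gives
$$
|\wick{Y^d}|\le C\,d!\,(qV^{1/2})^d\exp\big(V^{-1/2}|Y-\E Y|/q\big).
$$
The exponential factor has bounded $L^q$ norm. Taking $q=4p/d$, we get $\|D_\nu\|_{4p/d}\le(CpV^{1/2})^d$.

On an extended probability space, let $X'$ have the same conditional law as $X$ given $\cF_V$, and be conditionally independent of everything else. Then $\E[(X')^{p-d}D_\nu]=0$. Since $U^\la_v=U^\la_V-Z_\nu$, \eqref{E:local} shows that $\P(X\ne X')\le2\delta^\la(V)$. H\"older's inequality with exponents $\frac p{p-d},\frac{4p}d,\frac{4p}{3d}$ now yields
$$
|\E[X^{p-d}D_\nu]|=\big|\E\big[(X^{p-d}-(X')^{p-d})D_\nu\mathbf 1(X\ne X')\big]\big|
\le\|X\|_p^{p-d}\Big(CpV^{1/2}\delta^\la(V)^{3/(4p)}\Big)^d.
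$$
Sum over $\nu$, insert the result in \eqref{E:wick}, and use $\binom pd\le p^d$. This proves \eqref{E:moment}.

By \eqref{E:v0}, we have $|\psi(\zeta)|\le2$ for $|\zeta|\le v^{-1/2}$. So $|\mathfrak m_p|\le(Cpv^{1/2})^p$ by Cauchy's formula. If $\|X\|_p\ge3\Delta$, then the right side of \eqref{E:moment} is at most $\frac12\E X^p$, and so $\E X^p\le2|\mathfrak m_p|$. This proves the last claim.
\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Proposition \ref{P:moments}]
It is enough to treat even $p$. Define
$$
S=\sup_{|\la|\le N/2}\frac{\|X^\la_0\|_p}{w(\la)\sig},
$$
which is finite by \eqref{E:crude}.

Let $|\la|\le N/4$ and $V\ge v_0(\la)$. By \eqref{E:mean} and \eqref{E:v0}, the means of $U_V^{\la-1/\sig},U_V^\la,U_V^{\la+1/\sig}$ decrease in steps of at least $V/(2\sig)$. If the variables themselves fail to decrease, then $|X_V^{\la'}|\ge V/(4\sig)$ for one of the three slopes $\la'$. The difference $X_V^{\la'}-X_0^{\la'}$ is a centered Gaussian of variance $2V$, and $w(\la')\le3w(\la)$. Apply Markov's inequality, using the $p$th moment of $X_0^{\la'}$ and the $2p$th moment of the Gaussian. We obtain
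\begin{equation}\label{E:delta}
\delta^\la(V)\le\Big(\frac{C(S+p)v_0(\la)}V\Big)^p.
\end{equation}

Now apply Lemma \ref{L:moment} with $v=v_0(\la)$. By \eqref{E:delta},
$$
\Delta\le Cp^2v^{1/2}(S+p)^{3/4}\sum_{\nu\ge0}2^{\nu/2-3\nu/4}\le Cp^2v^{1/2}(S+p)^{3/4}.
$$
Also $\|X_0^\la\|_p\le\|X_v^\la\|_p+C(pv)^{1/2}$ and $v^{1/2}\le Cw(\la)\sig$. Therefore
$$
\|X_0^\la\|_p\le Cp^2(S+p)^{3/4}w(\la)\sig.
$$
For $N/4\le|\la|\le N/2$ we have $w(\la)\sig\ge N^{5/4}/16$, so the same bound follows from \eqref{E:crude}. Hence $S\le Cp^2(S+p)^{3/4}$, and so $S\le Cp^8$.

Returning to \eqref{E:delta}, for $|\la|\le1/\sig$ and $\kappa\ge2C_0$ we get $\delta^\la(\kappa\sig^2)\le(Cp^8/\kappa)^p$ for all even $p$. For large $\kappa$, the second claim follows by choosing $p$ close to a small multiple of $\kappa^{1/8}$. For bounded $\kappa$ it is trivial.
\end{proof}

\subsection{The lower bound}

The lower bound comes from the fourth cumulant, which cannot be produced by a Gaussian increment.

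\begin{proof}[Proof of Theorem \ref{T:stationary}.2]
Take $\la=0$ and $v=\kappa\sig^2$ with $\kappa\ge C_0$, and write $X=X^0_v$. By Proposition \ref{P:moments}, $\|X\|_4\le C\kappa^{1/2}\sig$, and the quantity $\Delta$ in Lemma \ref{L:moment} is at most $C\kappa^{-3}\sig$ for $p=2,4$. So the second and fourth cumulants of $X$ satisfy
\begin{equation}\label{E:cumulants}
\E X^2=\psi''(0)+O(\sig^2/\kappa),\qquad\E X^4-3(\E X^2)^2=\psi^{(4)}(0)+O(\sig^4/\kappa),
\end{equation}
with constants that do not depend on $\kappa$ or $N$. Using $M=N^2$ and $i\ge N^3/R$, we compute
$$
\psi''(0)=2v-2\mu'(0)=2\kappa\sig^2+O(\sig^4),\qquad
\psi^{(4)}(0)=96\Big(\frac j{M^4}-\frac i{N^4}\Big)\le-c\sig^4.
$$

Suppose that the theorem fails. Then there is a sequence of matched pairs with $N\to\infty$ and $\|\phi(0)-\phi(-1)\|_2=o(\sig)$. By Proposition \ref{P:moments}, we may assume that $\phi(0)/\sig$ converges in law to a variable $\xi$.

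Apply \eqref{E:local} to the matched pair $(P-1,P'-1)$ with shift $1$. Since $\delta^0(1)\to0$, the variable $G^0(P-1)-G^0(P')$ agrees with an $\cF_0$-measurable variable with probability tending to $1$. Here $\cF_0$ refers to the original pair. The same is then true of $\phi(-1)$, because $h(x')-h(x'-1)$ is $\cF_0$-measurable. On the other hand,
$$
X=\phi(0)-\big(h(x'+v)-h(x')\big),
$$
and the increment of $h$ here is independent of $\cF_0$. So for each fixed $\kappa$, $X/\sig$ converges in law to the sum of $\xi$ and an independent centered Gaussian of variance $2\kappa$. All moments converge as well, by Proposition \ref{P:moments}.

By \eqref{E:cumulants}, $\xi$ has variance at most $C/\kappa$ and fourth cumulant at most $-c+C/\kappa$. Letting $\kappa\to\infty$, we find that $\xi$ is constant and has a negative fourth cumulant. This is impossible.
\end{proof}

\section{From stationary profiles to the directed landscape}\label{S:landscape}

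In this section we transfer the stationary estimates to point-to-point values, and then prove the theorems from the introduction.

\subsection{Moving one endpoint}

We need a bound on exit points. Its proof follows the method of \cite{EJS}.

\begin{lemma}\label{L:exit}
Let $O$ be below $Q$, with $\st(Q)-\st(O)\ge1/(2R)$ and $|\sx(Q)-\sx(O)|\le2R$. Let $0<|\la|\le N/4$. With probability at least $1-Ce^{-c|\la|}$, every maximizer $z$ in
$$
G^\la(Q)=\max_z\ G^\la(O+z)+L(O+z,Q)
$$
has the same sign as $\la$.
\end{lemma}

\begin{proof}
By translation invariance, assume that the last coordinate of $O$ is $0$. The last coordinate $y$ of $Q$ is then positive, since $N$ is large. Let $c_\ell\in\{a,b\}$ be the drifts on a staircase between the two levels, and put
$$
\chi(\la)=\la y+\sum_\ell\frac2{\la-c_\ell}.
$$
Then $\chi'(0)=\sx(Q)-\sx(O)$ is bounded, and $\chi''\ge c$ on $[-N/2,N/2]$.

Let $B(z)=G^\la(O+z)-G^\la(O)-\la z$. This is a Brownian motion without drift, independent of the staircase. Define
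$$
T(\la_1,\la_2)=\max_z\ B(z)+\la_1(z\wedge0)+\la_2(z\vee0)+L(O+z,Q).
$$
Use the Cameron--Martin formula to change the drift on $[0,y]$ from $\la_2$ to $\la_1$, and then apply Lemma \ref{L:burke}. This gives
\begin{equation}\label{E:EJS}
\E\exp\Big(\frac{\la_1-\la_2}2T(\la_1,\la_2)\Big)=e^{(\la_1^2-\la_2^2)y/4}\prod_\ell\frac{\la_1-c_\ell}{\la_2-c_\ell}=\exp\Big(\frac12\int_{\la_2}^{\la_1}\chi\Big).
\end{equation}

Let $\la>0$, and suppose that $T(\la,\la)$ has a maximizer $z\le0$. Then so does $T(\la-1,\la)$, and hence $T(\la-1,\la)=T(\la-1,\la-2)$. By the Cauchy--Schwarz inequality and \eqref{E:EJS}, this has probability at most
$$
\E\exp\Big(\frac{T(\la-1,\la-2)-T(\la-1,\la)}4\Big)\le\exp\Big(\frac14\int_{\la-2}^{\la-1}\chi-\frac14\int_{\la-1}^\la\chi\Big)\le Ce^{-c\la}.
$$
If $\la<0$ and there is a maximizer $z\ge0$, then in the same way $T(\la+2,\la+1)=T(\la,\la+1)$. This has probability at most $\exp\big(\frac14\int_{\la+1}^{\la+2}\chi-\frac14\int_\la^{\la+1}\chi\big)\le Ce^{-c|\la|}$.
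\end{proof}

\begin{proof}[Proof of Theorem \ref{T:move}]
Set $\theta=\log^3N$ and $v=\sig^2\log^{17}N$, and let
$$
(\la_0,\la_1,\la_2,\la_3)=(-\theta-1/\sig,\ -\theta,\ \theta,\ \theta+1/\sig).
$$
Let $\Omega$ be the event that $U_v^{\la_0}>U_v^{\la_1}$, that $U_v^{\la_2}>U_v^{\la_3}$, and that the conclusion of Lemma \ref{L:exit} holds for all four slopes and all $Q\in\{P,P',P'+v\}$. By that lemma and Proposition \ref{P:moments},
\begin{equation}\label{E:Omega}
\P(\Omega^c)\le C\exp(-c\log^{17/8}N).
\end{equation}

Let $z_0$ be the last coordinate of $O$. We define five functions at the level of $O$. Let $V$ equal $0$ at $z_0$ and $-\infty$ elsewhere. Let $V_r$ be $G^{\la_r}$, set to $-\infty$ on $(z_0,\infty)$ for $r=0,1$ and on $(-\infty,z_0)$ for $r=2,3$. Then
$$
V_0\preceq V_1\preceq V\preceq V_2\preceq V_3,
$$
and these relations persist under evolution. The evolution of $V$ is $L(O,\cdot)$. On $\Omega$, the evolution of $V_r$ agrees with $G^{\la_r}$ at $P$, $P'$ and $P'+v$.

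Work on $\Omega$. Apply Proposition \ref{P:deterministic}.1 at the level $(k+i,m+j)$, with $x'+v$ in place of $x'$. We do this once for the five evolved functions, and once for $G^{\la_0},G^{\la_1},G^0,G^{\la_2},G^{\la_3}$. This shows that
$$
L(O,P)-L(O,P'+v)\quad\text{and}\quad U^0_v\quad\text{both lie in }[U_v^\theta,U_v^{-\theta}].
$$
Write $D^\la=G^\la(P'+v)-G^\la(P')$. The relations $\preceq$ at the level of $P'$ show that
$$
L(O,P'+v)-L(O,P')\quad\text{and}\quad D^0\quad\text{both lie in }[D^{-\theta},D^\theta].
$$
Adding these two statements, on $\Omega$ we have
$$
|\cE|\le Y:=U_v^{-\theta}-U_v^\theta+D^\theta-D^{-\theta}.
$$
By \eqref{E:mean} and \eqref{E:v0},
$$
|\E Y|=|\mu(-\theta)-\mu(\theta)+4\theta v|\le C\sig^2\log^{20}N.
$$
By Proposition \ref{P:moments}, $\|Y\|_{\log N}\le C\sig\log^8N+C(v\log N)^{1/2}\le C\sig\log^9N$.

It remains to discard $\Omega^c$. The values $L(O,P)$ and $L(O,P')$ are bounded by the sum of the oscillations of at most $CN^6$ lines on an interval of length $CN^2$. Hence $\|\cE\|_{2\log N}\le N^C$. By \eqref{E:Omega} and the Cauchy--Schwarz inequality, both $\|\cE\mathbf 1_{\Omega^c}\|_{\log N}$ and $\E|Y|\mathbf 1_{\Omega^c}$ decay faster than any power of $N$. Since $\E|\cE|\mathbf 1_\Omega\le\E Y+\E|Y|\mathbf 1_{\Omega^c}$, the variable $\cE$ is negligible.
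\end{proof}

\subsection{Moving both endpoints}

\begin{proof}[Proof of Theorem \ref{T:expansion}]
Let $G^*(P)$ be the stationary profile of drift $0$ in the rotated array, evaluated at $-P$. Rotation reverses the signs of $\sx$ and $\st$, so it sends matched pairs to matched pairs, in the opposite order. Suppose that both points of a matched pair $(P,P')$ are below $Q$, with $\st(Q)-\st(P)\ge2/R$ and $|\sx(Q)-\sx(P)|\le R/2$. Then Theorem \ref{T:move} and Lemma \ref{L:array}.3 give
\begin{equation}\label{E:source}
L(P,Q)-L(P',Q)=G^*(P)-G^*(P')+\text{a negligible variable}.
\end{equation}

Fix $u=(x,s;y,t)\in K$. For $\eta\in\R$, define
\begin{align*}
P(\eta)&=\big(\fl{(s-\eta)a^3/8}+1,\ \fl{\eta b^3/8},\ x-a(s-\eta)/4-b\eta/4\big),\\
Q(\eta)&=\big(\fl{(t-\eta)a^3/8},\ \fl{\eta b^3/8},\ y-a(t-\eta)/4-b\eta/4\big).
\end{align*}
Set $P_a=P(0)$, $Q_a=Q(0)$, $P_b=P(s)+(-1,1,0)$ and $Q_b=Q(t)$. Then
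$$
\cL^a(u)=L(P_a,Q_a)-\frac{N^2}4(t-s),\qquad\cL^b(u)=L(P_b,Q_b)-\frac{M^2}4(t-s).
$$

The macroscopic coordinates of $P(\eta)$ and $P_b$ are $(x,s)+O(N^{-2})$, and those of $Q(\eta)$ are $(y,t)+O(N^{-2})$. The two level coordinates are monotone in $\eta$, in opposite directions. So any two points $Q(\eta)$ form a matched pair in some order, as do any two points $P(\eta)$. The same holds for $P(s),P_b$ and for $P_a,P_b$.

The point $P(\eta)$ is below $Q(\eta')$ whenever $0\le\eta'-\eta\le t-s$. Within this strip we can travel from $(\eta,\eta')=(0,0)$ to $(s,t)$ by changing one coordinate at a time. The number of steps and the size of the coordinates are bounded in terms of $K$. In one last step, replace $P(s)$ by $P_b$. If $R$ is large, then each step is covered by Theorem \ref{T:move} or by \eqref{E:source}. The profile terms telescope, and we obtain
$$
L(P_a,Q_a)-L(P_b,Q_b)=\big[G^*(P_a)-G^*(P_b)\big]+\big[G^0(Q_a)-G^0(Q_b)\big]+\text{a negligible variable}.
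$$
By \eqref{E:mean}, the two brackets have means $-s(N^2-M^2)/4$ and $t(N^2-M^2)/4$, up to $O(1/N)$. Let $\Phi^*(x,s)$ and $\Phi(y,t)$ be the brackets minus their means. This proves \eqref{E:expansion}. Together with Theorem \ref{T:stationary}.1, it gives the first bound in \eqref{E:cauchy}, and also
$$
\|\cL^a(u)-\cL^b(u)\|_{\log N}\le C\sig\log^9N.
$$

To pass to the supremum, partition $K$ into at most $N^C$ sets of diameter at most $N^{-100}$, on each of which the levels of $P_a,Q_a,P_b,Q_b$ are constant. Choose one point in each set. Taking a maximum over $N^C$ points increases the $L^{\log N}$ norm by a factor of at most $e^C$.

Within one set, the last coordinates of the four points vary by at most $N^{-97}$, and the centering terms by at most $N^{-95}$. If the endpoints of a path move by at most $N^{-97}$, we can adapt the path by moving each jump time by at most this amount. So the last passage values vary by at most twice the sum of the moduli of continuity of $CN^6$ lines, at scale $N^{-97}$, on an interval of length $CN^2$. This sum has $L^{\log N}$ norm at most $1/N$. The second bound in \eqref{E:cauchy} follows.
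\end{proof}

\begin{proof}[Proof of Theorem \ref{T:construction}]
By Lemma \ref{L:array}.1, the Pitman arrays on increasing rectangles are consistent. So their axes give a coupling of the full environments $B^a$ and $B^b$. Glue these couplings along the sequence $a_n=-2^n$. By \eqref{E:cauchy}, $\cL^{a_n}$ converges almost surely to a limit $\cL$, uniformly on compact sets and at the stated rate. For general $a$, glue $B^a$ to the environment $B^{a_n}$ with $|a|<|a_n|\le2|a|$, and use \eqref{E:cauchy} once more.

It remains to check that $\cL$ is continuous. On a compact set $K$, the function $\cL^a$ is continuous except where the level of an endpoint changes by one. The points $(k+1,0,z)$ and $(k,0,z)$ form a matched pair with $\mu(0)=-2/N$. By Theorem \ref{T:stationary}.1, Theorem \ref{T:move} and \eqref{E:source}, the effect of such a change has $L^{\log N}$ norm at most $C\sig\log^9N$. The partition argument above gives the same bound for the supremum over $K$. So the largest jump of $\cL^{a_n}$ on $K$ tends to $0$ almost surely, and the uniform limit is continuous.
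\end{proof}

\subsection{The rate in the RSK coupling}\label{SS:main-proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
\textbf{Upper bounds.} Put $b_n=-|a|^{2^n}$, so that $b_0=a$. By Lemma \ref{L:identify}, the bounds \eqref{E:cauchy} apply to each pair $(\cL^{b_n},\cL^{b_{n+1}})$ in the RSK coupling. The sum of these bounds over $n\ge0$ is at most a constant times the first term. By Theorem \ref{T:DV}, $\cL^{b_n}\to\cL$ in probability. Fatou's lemma now gives the upper bounds in parts 1 and 2. Part 3 follows from part 2 with large $p$, by Markov's inequality and the Borel--Cantelli lemma.

\textbf{Lower bound at one of two points.} Fix $u=(x,s;y,t)$. By Lemma \ref{L:identify}, the law of $\cL^a(u)-\cL^b(u)$ is unchanged by a common translation of $x$ and $y$. Letting $b\to-\infty$, the same holds for $\cL^a(u)-\cL(u)$. So we may write its standard deviation as $\varsigma_a(y-x)$, with $s,t$ fixed.

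If $t\ne0$, let $u'=(x,s;y-1,t)$. Take $b=-a^2$. By \eqref{E:expansion},
$$
(\cL^a-\cL^b)(u)-(\cL^a-\cL^b)(u')=\Phi(y,t)-\Phi(y-1,t)+\text{a negligible variable}.
$$
The matched pair formed by $Q_a$ and $Q_b$ has $i=|t|N^3/8+O(1)$. So by Theorem \ref{T:stationary}.2, the right side has standard deviation at least $c\sig$. If $t=0$, then $s\ne0$, and the same argument applies with $u'=(x+1,s;y,t)$ and $\Phi^*$ in place of $\Phi$. By the upper bound, replacing $\cL^b$ with $\cL$ costs only $O(\sig^2)$ in $L^2$. In both cases we conclude that
\begin{equation}\label{E:two}
\varsigma_a(y-x)+\varsigma_a(y-x-1)\ge c\sig.
\end{equation}

\textbf{Lower bound at every point.} We use a symmetry of $\cL$ to compare the two terms in \eqref{E:two}. Define $\rho=1+O(1/N)$ and $\Theta$ by
$$
\rho^2=1-\frac1{y-x+N(t-s)/4},\qquad\Theta(z,r)=\Big(\rho^2z-\frac{a\rho^2(\rho-1)}2r,\ \rho^3r\Big).
$$
Let $\tilde\cL$ be the directed landscape obtained from $\cL$ and $\Theta$ in Proposition \ref{P:landscape}.1. The map $\Theta$ preserves the line $\{(-ar/2,r):r\in\R\}$ that appears in \eqref{E:coupling}. So the environment of $\tilde\cL$ is $\rho^{-1}B^a_k(\rho^2z)$, plus a deterministic linear function that does not depend on $k$. It follows that
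$$
\tilde\cL^a(u)-\tilde\cL(u)=\rho^{-1}\big(\cL^a(\tilde u)-\cL(\Theta u)\big)+\text{a constant}.
$$
Here $\Theta$ acts on both endpoints of $u$, and $\tilde u=(\tilde x,s;\tilde y,t)$ is given by
$$
\tilde x=\rho^2x-(\rho^2-1)as/4,\qquad\tilde y=\rho^2y-(\rho^2-1)at/4.
$$
Our choice of $\rho$ gives $\tilde y-\tilde x=y-x-1$, and $\tilde u$ stays in a fixed compact set. Since $(\rho^2-1)/4-\rho^2(\rho-1)/2=O(N^{-2})$, we have $|\Theta u-\tilde u|=O(1/N)$. By Proposition \ref{P:landscape}.2, $\|\cL(\Theta u)-\cL(\tilde u)\|_2=O(N^{-3/10})=o(\sig)$. Therefore
$$
\varsigma_a(y-x)=\rho^{-1}\varsigma_a(y-x-1)+o(\sig).
$$
With \eqref{E:two}, this gives $\varsigma_a(y-x)\ge c\sig$.

Finally, let $X=\cL^a(u)-\cL(u)$. Then $c\sig\le\|X\|_2\le\|X\|_1^{1/3}\|X\|_4^{2/3}$ and $\|X\|_4\le C\sig$. Hence $\|X\|_p\ge\|X\|_1\ge c\sig$.
\end{proof}

\begin{remark}
The terms $\Phi$ and $\Phi^*$ cancel in the alternating sum
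$$
\cL(x_1,s;y_1,t)+\cL(x_2,s;y_2,t)-\cL(x_1,s;y_2,t)-\cL(x_2,s;y_1,t),
$$
which is the mass of a rectangle under the shock measure. Summing \eqref{E:expansion} along the sequence $b_n$ therefore shows that these sums converge faster than $\cL^a$ itself. Their $L^1$ error is at most $C|a|^{-1/2}\log^{20}|a|$.
\end{remark}

\end{document}
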